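\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\An}{\mathcal{A}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\tw}{tw}

\title{Torus Homeomorphisms: Translations and Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

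\begin{abstract}
We determine the distortion elements of the group of homeomorphisms of the $2$--torus isotopic to the identity. They are exactly the pseudo-rotations, the homeomorphisms whose rotation set is a point. This proves the torus case of Militon's conjecture that non-spreading surface homeomorphisms are distorted. We fragment a conjugate of a pseudo-rotation into boundedly many pieces supported in annuli, and use translations and a swindle to spell each piece efficiently in four letters. In contrast, the $3$--torus has an undistorted homeomorphism whose iterates have uniformly bounded displacement in the universal cover.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a compact orientable surface, and let $\Homeo_0(\Sigma)$ be its group of homeomorphisms isotopic to the identity. An element $f$ is \emph{distorted} if it lies in a subgroup generated by a finite set $S$ whose word length satisfies $|f^n|_S/n\to0$. Distortion is a basic tool for showing that groups such as lattices cannot act on surfaces \cite{FH06}, so one would like to recognize it from the dynamics of $f$.

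There is one evident obstruction. Lift $f$ to the universal cover, and let $d_n$ be the diameter of the image of a fundamental domain under the $n$th iterate. If $f$ is distorted, then $d_n/n\to0$. Homeomorphisms with $d_n/n\to 0$ are called \emph{non-spreading}. On the torus $\T^2$ they are the \emph{pseudo-rotations}, the homeomorphisms whose rotation set \cite{MZ89} is a single point. Militon \cite{Mil14} conjectured that there is no other obstruction.

Calegari and Freedman \cite{CF06} had shown that every element of $\Homeo_0(S^2)$ is distorted. Militon proved that $f$ is distorted under the stronger hypothesis $d_n\log d_n/n\to0$ \cite{Mil14}, and later proved his conjecture for surfaces with non-empty boundary \cite{Mil18}. The later proof finds conjugates of $f$ close to the identity or to a rotation. Such conjugates had been found for irrational pseudo-rotations of the annulus in \cite{BCLP04}, and for certain torus diffeomorphisms in \cite{Kwa03}. To our knowledge, the conjecture has remained open on every closed surface of positive genus. We prove it for the torus.

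\begin{introthm}\label{thmA}
An element of $\Homeo_0(\T^2)$ is distorted if and only if it is a pseudo-rotation. Moreover, the elements of any countable set of pseudo-rotations are all distorted in one finitely generated subgroup of $\Homeo_0(\T^2)$.
\end{introthm}

No hypothesis is made on regularity, on the rotation vector, or on the rate at which $d_n/n$ tends to zero. For instance, the theorem applies to every uniquely ergodic element of $\Homeo_0(\T^2)$, and to the examples of \cite{KK09,KT14}, whose deviations are unbounded in every direction.

The logarithm in Militon's criterion has a simple source. He fragments $f^n$ into about $d_n$ small pieces. These may all be different, so naming one of them in a finitely generated group takes about $\log d_n$ symbols. We remove the logarithm by bounding the number of \emph{different} pieces. For $g\in\Homeo_0(\T^2)$, let $\|g\|$ be the diameter of the set of displacement vectors of a lift. Call $g$ a \emph{letter} if $\|g\|\le3$.

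\begin{introthm}\label{thmB}
There is a constant $C$ such that every pseudo-rotation $g$ is conjugate in $\Homeo_0(\T^2)$ to a word of length at most $C(\|g\|+1)$ in at most $C$ letters.
\end{introthm}

Our method is adapted from the work of Malestein and Tao on self-similar surfaces \cite{MT21}. They fragment a homeomorphism into boundedly many pieces, each supported in a half-space $H$. They then use an $H$--translation and a swindle to write each piece as a commutator. Here annuli replace half-spaces, and both steps need an additional argument.

For the swindle, we stack the small factors of a piece along the translates of a band. Powers of a single letter then carry out these factors in order. Combined with the finite form of the swindle from \cite{BIP08,Tsu08}, this spells the piece in four letters, with length proportional to its displacement.

Bounded fragmentation is false on the torus in general, by Bowden, Hensel and Webb \cite{BHW22}. We show that it holds for a suitable conjugate of a pseudo-rotation, with linear control on the displacement of the pieces. We use a version of their fine curve graph, whose relation to rotation sets was found in \cite{BHMMW22}, and the bicorn curves of \cite{PS17,Ras20}. The main new point is that a short path in this graph can be replaced by a short path of curves that are small in the universal cover.

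Militon's conjecture and his fragmentation estimate are special to surfaces: their analogues fail in dimension three.

\begin{introthm}\label{thmC}
There is an undistorted element of $\Homeo_0(\T^3)$ with a lift $\tilde f$ such that $|\tilde f^n(v)-v|$ is bounded uniformly in $n\in\Z$ and $v\in\R^3$.
\end{introthm}

We do not settle the conjecture for closed surfaces of genus at least two. There the complement of a curve is not an annulus, and our swindle does not apply to it. We also do not decide whether every pseudo-rotation of $\T^2$ has conjugates close to a rotation.

Section \ref{sec:prelim} fixes notation, and Section \ref{sec:swindle} contains the swindles. Theorem \ref{thmB} is proved in Section \ref{sec:frag}, and Theorem \ref{thmA} is deduced in Section \ref{sec:dist}. Section \ref{sec:three} proves Theorem \ref{thmC} and can be read independently.

\section{Preliminaries}\label{sec:prelim}

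The symbol $C$ denotes a universal constant, which may change from one occurrence to the next.

\subsection{Displacement and words}

Let $p\colon\R^2\to\T^2=\R^2/\Z^2$ be the projection. The group $G=\Homeo_0(\T^2)$ consists of the homeomorphisms whose lifts commute with $\Z^2$. Its piecewise linear (PL) elements are uniformly dense. For $g\in G$ set
\[
\|g\|=\diam\{\tilde g(v)-v : v\in\R^2\}.
\]
This does not depend on the lift $\tilde g$, and it satisfies $\|g^{-1}\|=\|g\|$ and $\|gh\|\le\|g\|+\|h\|$. It differs from $\diam\tilde g([0,1]^2)$ by at most $\sqrt2$. So $f$ is a pseudo-rotation exactly when $\|f^n\|/n\to0$.

\begin{definition}
A \emph{letter} is an element $g\in G$ with $\|g\|\le3$. An element of $G$ is a \emph{$(k,m)$--word} if it is a product of at most $m$ factors, chosen from some set of at most $k$ letters and their inverses.
\end{definition}

Translations of $\T^2$ are letters. The product of a $(k,m)$--word and a $(k',m')$--word is a $(k+k',m+m')$--word.

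Cover $\T^2$ by the nine closed squares of side $1/2$ centered at the points of $\frac13\Z^2/\Z^2$. We call them the \emph{standard squares}. A homeomorphism supported in one of them is a letter. We use the following consequence of Militon's fragmentation estimate.

\begin{theorem}[\cite{Mil14}; see also \cite{MR18}]\label{thm:militon}
For each $K$ there is $L$ such that every $g\in G$ with $\|g\|\le K$ is a product of at most $L$ homeomorphisms, each supported in a standard square.
\end{theorem}

\subsection{Curves and their sizes}

A \emph{curve} is an essential PL simple closed curve in $\T^2$. It is \emph{linear} if it is a closed Euclidean geodesic. A \emph{line} of a curve $z$ is a component of $p^{-1}(z)$. The lines of $z$ are linearly ordered. Each is invariant under a primitive vector $\pm\sigma\in\Z^2$, and two curves are \emph{parallel} if they have the same $\pm\sigma$.

A \emph{period} of $z$ is an arc of a line joining a point $v$ to $v+\sigma$. The \emph{size} $|z|$ is the supremum of the diameters of the periods. Thus $|z|\ge|\sigma|\ge1$, and $|gz|\le|z|+\|g\|$ for PL $g\in G$. If one period has diameter $D$, then $|z|\le2D$. Let $a_0=p(\R\times\{0\})$.

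For any homeomorphism $\psi$ of $\T^2$, put $\size(\psi)=\diam\tilde\psi([0,1]^2)$. Let $A\in\mathrm{GL}_2(\Z)$ be its action on homology. The columns of $A$ have length at most $\size(\psi)$. Hence $\psi A^{-1}\in G$, and for all $g\in G$,
\begin{equation}\label{eq:size}
\|\psi A^{-1}\|\le3\size(\psi),\qquad \|AgA^{-1}\|\le2\size(\psi)\,\|g\|.
\end{equation}

\begin{lemma}\label{lem:frame}
Let $z$ and $e$ be non-parallel curves of size at most $R$. There are a path $\delta$ in $e$, which is an arc or all of $e$, and a PL homeomorphism $\psi$ of $\T^2$ such that:
\begin{itemize}
\item $\psi(a_0)=z$ and $\size(\psi)\le8R$;
\item $\psi^{-1}(\delta)$ is the projection of the segment from $(0,0)$ to $(0,1)$, or of the segment from $(0,0)$ to $(\frac12,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
A period of $e$ that starts on a line of $z$ ends on a different line. So it contains an arc $\tilde\delta$ that joins two consecutive lines and has its interior between them. Let $\delta=p(\tilde\delta)$. Cutting $\T^2$ along $z\cup\delta$ gives a disc, so there is a PL homeomorphism $\psi$ carrying $a_0$ to $z$ and one of the two segments to $\delta$. The first segment is used when the endpoints of $\delta$ coincide.

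A lift of the disc is bounded by two translates of $\tilde\delta$ and two periods of $z$, so its diameter is at most $4R$. The set $\tilde\psi([0,1]^2)$ is covered by at most two adjacent lifts.
\end{proof}

A \emph{straightener} of $z$ is an element $h\in G$ such that $h^{-1}(z)$ is linear.

\begin{corollary}\label{cor:straight}
Every curve $z$ has a PL straightener $h$ with $\|h\|\le24|z|$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:frame} with $e$ a horizontal or vertical circle, and take $h=\psi A^{-1}$.
\end{proof}

\section{Translations and the swindle}\label{sec:swindle}

\subsection{Homeomorphisms of an annulus}

Fix a linear curve $\ell$ of length $\lambda\ge1$. Its complement is the flat annulus
\[
\An=(\R/\lambda\Z)\times(0,w),\qquad w=1/\lambda\le1,
\]
with coordinates $(x,y)$. A \emph{unit move} is a compactly supported homeomorphism of $\An$ with a lift to $\R\times(0,w)$ that is the identity near both boundary lines and changes $x$ by at most $1$. Extended by the identity, a unit move is a letter.

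A \emph{band} is a set $(\R/\lambda\Z)\times I$ with $I$ an interval. A compactly supported homeomorphism of the form $(x,y)\mapsto(x,\phi(y))$ is \emph{vertical}. Following \cite{MT21}, for a compact band $H$ we call a vertical homeomorphism $t$ an \emph{$H$--translation} if the bands $t^i(H)$, $i\ge0$, are pairwise disjoint. Any open band containing $H$ supports an $H$--translation.

Composing a unit move with vertical homeomorphisms gives a unit move. So does multiplying unit moves supported in disjoint bands.

\begin{lemma}\label{lem:swindle}
A product of $m$ unit moves is a $(4,4m+3)$--word.
\end{lemma}

\begin{proof}
Let $u=g_m\cdots g_1$, and put $u_i=g_i\cdots g_1$ and $u_0=\id$. Choose a compact band $H_0$ containing the supports of the $g_i$. Let $s$ be an $H_0$--translation supported in a compact band $H$, and let $t$ be an $H$--translation. Define
\[
\Phi=\prod_{j=0}^{m-1}s^ju_{m-j}s^{-j},\qquad r=\prod_{j=1}^{m}s^jg_{m-j+1}s^{-j}.
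\]
The commutator $\Phi s\Phi^{-1}s^{-1}$ equals $u$ on $H_0$. For $1\le j\le m$, its restriction to $s^j(H_0)$ is the conjugate by $s^j$ of $u_{m-j}u_{m-j+1}^{-1}=g_{m-j+1}^{-1}$. Elsewhere it is the identity. Therefore
\begin{equation}\label{eq:comm}
u=\Phi s\Phi^{-1}s^{-1}r,
\end{equation}
and $r$ is a unit move.

Next, $\Phi=F_m\cdots F_1$, where $F_i=\prod_{j=0}^{m-i}s^jg_is^{-j}$ is a unit move supported in $H$. Store these factors along the translates of $H$, by setting
\[
q=t\prod_{i=1}^m t^{i-1}F_it^{1-i}.
\]
This is again a unit move. By induction, $q^i$ agrees with $t^iF_i\cdots F_1$ on $H$ for $i\le m$. So $t^{-m}q^m$ agrees with $\Phi$ on $H$. Since $s$ is supported in $H$, conjugating $s$ by either map gives the same result, and \eqref{eq:comm} becomes
\[
u=t^{-m}q^m\,s\,q^{-m}t^m\,s^{-1}r.\qedhere
\]
\end{proof}

The next lemma is a form of Militon's estimate for the annulus. We include a proof because the dependence on $\lambda$ matters.

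\begin{lemma}\label{lem:unit}
If $u\in G$ has compact support in $\An$, then $u$ is a product of at most $C(\|u\|+\lambda)$ unit moves.
\end{lemma}

\begin{proof}
The lift of $u$ that fixes one line of $\ell$ fixes all of them, and it moves points by at most $\|u\|$. At the cost of one unit move, we may assume that $u$ is PL.

A \emph{box move} is a homeomorphism compactly supported in a box $I\times(0,w)$, where $I$ is an open interval of length at most $\lambda$. A box move $b$ is a product of at most $2\lceil\lambda\rceil+1$ unit moves. To see this, choose a box move $c$ that preserves $y$ and compresses the support of $b$ to width at most $1$. Then $cbc^{-1}$ is a unit move. Linear interpolation between $\id$ and $c$ writes $c$ as a product of $\lceil\lambda\rceil$ unit moves. So it suffices to write $u$ as a product of at most $C(\|u\|/\lambda+1)$ box moves.

Let $\Gamma$ be the image of $\{0\}\times(0,w)$ under the lift of $u$. Take a family of vertical lines spaced $\lambda/3$ apart, transverse to $\Gamma$ and not containing $\{x=0\}$. Then $\Gamma$ meets at most $6\|u\|/\lambda+1$ of them.

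Suppose $\Gamma$ meets a line to the right of $0$, and let $V$ be the rightmost such line. Each arc of $\Gamma$ to the right of $V$ bounds a disc together with a segment of $V$. The union $E$ of these discs lies between $V$ and the next line. There is a box move, supported in a thin neighborhood of $E$, that pushes $E$ across $V$ and leaves $\Gamma$ disjoint from $V$.

The lift of this move also acts near the translates $E-(j\lambda,0)$ with $j\ge1$. The arc $\Gamma$ is disjoint from its own translates. So if it meets $E-(j\lambda,0)$, it already crosses $V-(j\lambda,0)$, which is the only line of the family near that set. Hence no new line is met, and the number of lines meeting $\Gamma$ drops. The same argument applies on the left.

Eventually $\Gamma$ lies between two adjacent lines. By the Schoenflies theorem, one further box move makes the map the identity near $\{0\}\times(0,w)$. What remains is a box move.
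\end{proof}

\begin{proposition}\label{prop:stab}
Suppose $g\in G$ carries a linear curve $\ell$ to a linear curve, and $\|g\|,|\ell|\le R$. Then $g$ is a $(10,CR)$--word.
\end{proposition}

\begin{proof}
After composing with a translation, which costs one letter, we may assume that $g$ preserves $\ell$ and fixes a point of it. Its restriction to $\ell$ then lifts to a map $\phi$ with $|\phi(x)-x|\le|\ell|$. In a thin collar of $\ell$, let
\[
g_1(x,y)=\bigl(x+\chi(y)(\phi(x)-x),\,y\bigr),
\]
where $\chi$ is a bump function with values in $[0,1]$ and $\chi(0)=1$. Then $\|g_1\|\le2R$, and the support of $g_1$ misses a linear curve parallel to $\ell$.

The map $g_2=g_1^{-1}g$ fixes $\ell$ pointwise. Conjugate it by a slight compression of the closure of $\An$ in the $y$--direction, and extend by the identity. This gives $g_3\in G$ with compact support in $\An$, so close to $g_2$ that $g_2g_3^{-1}$ is a letter. Now apply Lemmas \ref{lem:unit} and \ref{lem:swindle} to $g_1$ and $g_3$.
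\end{proof}

\subsection{Sequences of letters}

Infinite swindles put any sequence of letters into a finitely generated group. This is due to Calegari and Freedman \cite{CF06}, and a sharper form appears in \cite{Mil14}.

\begin{lemma}\label{lem:embed}
For every sequence of letters $g_1,g_2,\dots$ there is a finite set $S\subset G$ with $|g_i|_S\le Ci$ for all $i$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:militon}, each letter is a product of boundedly many elements supported in standard squares. So it suffices to treat a sequence supported in one standard square $B$.

Choose a closed disc $Z$ containing $B$ in its interior. Let $s$ be supported in $Z$, with the sets $s^n(B)$, $n\ge0$, pairwise disjoint and shrinking to a point. Let $t\in G$ be supported in a larger disc, with the sets $t^n(Z)$ pairwise disjoint and shrinking to a point. The products
\[
\hat g_i=\prod_{n\ge0}s^ng_is^{-n},\qquad F=\prod_{i\ge1}t^i\hat g_it^{-i}
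\]
define elements of $G$, and $g_i=\hat g_is\hat g_i^{-1}s^{-1}$. The map $t^{-i}Ft^i$ agrees with $\hat g_i$ on $Z$. Hence $g_i$ is the commutator of $t^{-i}Ft^i$ and $s$, a word of length $4i+4$ in $F,s,t$.
\end{proof}

\section{Fragmentation of pseudo-rotations}\label{sec:frag}

Let $\CC$ be the graph whose vertices are the curves, with two curves adjacent if they have at most three points in common. Write $d$ for its metric. PL homeomorphisms act on $\CC$ by isometries. Theorem \ref{thmB} rests on two propositions.

\begin{proposition}\label{prop:fixed}
For every pseudo-rotation $g$ there is a curve $z$ with $|z|\le C(\|g\|+1)$ such that $d(z,g'z)\le C$ for all PL $g'\in G$ sufficiently close to $g$.
\end{proposition}

\begin{proposition}\label{prop:short}
For every $K$ there is $C_K$ with the following property. Let $b\in G$ be PL, and let $\ell$ be a linear curve with $d(\ell,b\ell)\le K$ and $\|b\|,|\ell|\le R$. Then $b$ is a $(C_K,C_KR)$--word.
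\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $z$ from Proposition \ref{prop:fixed}, and a PL straightener $h$ of $z$ from Corollary \ref{cor:straight}. Put $\ell=h^{-1}(z)$. Both $\|h\|$ and $|\ell|$ are at most $C(\|g\|+1)$.

Choose a PL element $g'$ so close to $g$ that Proposition \ref{prop:fixed} applies, that $\|g'\|\le\|g\|+1$, and that $h^{-1}gg'^{-1}h$ is a letter. Then $b=h^{-1}g'h$ satisfies
\[
\|b\|\le C(\|g\|+1),\qquad d(\ell,b\ell)=d(z,g'z)\le C.
\]
So Proposition \ref{prop:short} applies to $b$. Since $h^{-1}gh$ is the product of a letter and $b$, the theorem follows.
\end{proof}

The rest of this section proves the two propositions.

\subsection{An almost fixed curve of small size}

We first bound distances in $\CC$. Let $\theta\colon\T^2\to\R/\Z$ be the second coordinate.

\begin{lemma}\label{lem:dist}
\leavevmode
\begin{itemize}
\item[(i)] If some period of $c$ meets at most three lines of $z$, then $d(z,c)\le19$.
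\item[(ii)] If $g\in G$ is PL, then $d(a_0,ga_0)\le4\|g\|+7$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\rho\colon\T^2\to\R$ be PL with $|\rho|\le M$. We claim that, for a generic value, the level set of $\theta+\rho$ contains a curve within distance $4M+2$ of $a_0$.

Put $n=\lfloor4M\rfloor+1$ and $\theta_i=\theta+\frac in\rho$. Consecutive maps $\theta_i$ differ by less than $1/4$. Starting from the given value of $\theta_n$, choose generic values for $\theta_{n-1},\dots,\theta_0$, each more than $1/4$ from the previous one in $\R/\Z$. Consecutive level sets are then disjoint. Each is a homologically non-trivial closed $1$--manifold, so it contains a curve. The level set of $\theta_0$ is a horizontal circle, and the claim follows.

For (ii), write $\theta\circ g^{-1}=\theta+\rho$ with $|\rho|\le\|g\|+1$. The level sets of this map are equal to $ga_0$ or disjoint from it.

For (i), we may assume $z=a_0$. On the given period, the height ranges over an interval of length less than $4$. Its net change $k$ satisfies $|k|\le3$. On this period, replace the height by a PL function with the same end values which is strictly monotone, or constant if $k=0$. The difference of the two functions descends to $c$, and extends to a PL function $\rho$ on $\T^2$ with $|\rho|\le4$. A generic level set of $\theta+\rho$ meets $c$ in $|k|\le3$ points. So $d(a_0,c)\le18+1$.
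\end{proof}

A \emph{bicorn} of $(a,b)$ is $a$, or $b$, or a curve formed by an arc of $a$ and an arc of $b$ that meet exactly in their endpoints. It has a period of diameter at most $|a|+|b|$, so its size is at most $2(|a|+|b|)$.

\begin{lemma}\label{lem:surgery}
Let $z$ be a curve, divided into two arcs $\alpha$ and $\beta$. Suppose every period of $c$ meets at least four lines of $z$. Then, possibly after exchanging $\alpha$ and $\beta$, there is a curve $z'=\xi\cup\gamma$ with $d(z,z')\le19$, where $\xi$ is an arc of $\alpha$, and $\gamma$ is an arc of $c$ with interior disjoint from $\alpha$. The lifts of $\gamma$ join distinct lines of $z$ and meet at most three of them. No exchange is needed if $\beta\subset c$ or $\beta\cap c=\emptyset$.
\end{lemma}

\begin{proof}
Let $Q$ be a minimal subarc of a period of $c$ that meets three lines of $z$. It meets exactly three, so it is a proper subarc and projects injectively. Two of the three lines meet $Q$ in lifts of the same arc, say $\alpha$.

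If $\beta\cap c=\emptyset$, this arc must be $\alpha$. If $\beta\subset c$, then $Q$ contains an endpoint of every lift of $\beta$ that it meets, so again we may use $\alpha$.

Thus $Q$ has a subarc $\tilde\gamma$ whose interior misses $p^{-1}(\alpha)$ and whose endpoints lie in $p^{-1}(\alpha)$, on distinct lines. Close up $\gamma=p(\tilde\gamma)$ by an arc $\xi\subset\alpha$. The resulting simple loop does not lift to a loop, so it is a curve. It has a period meeting at most three lines of $z$, and Lemma \ref{lem:dist}(i) applies.
\end{proof}

We use the following criterion of Masur--Schleimer and Bowditch \cite[Proposition 3.1]{Bow14}. Suppose each pair of vertices $a,b$ of a graph lies in a given connected subgraph $\mathcal L(a,b)$, and that for some $D$:
\begin{itemize}
\item $\mathcal L(a,b)$ lies in the $D$--neighborhood of $\mathcal L(a,c)\cup\mathcal L(c,b)$ for all $a,b,c$;
\item $\mathcal L(a,b)$ has diameter at most $D$ when $d(a,b)\le1$.
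\end{itemize}
Then the graph is Gromov hyperbolic, and $\mathcal L(a,b)$ is within Hausdorff distance $D'$ of every geodesic from $a$ to $b$, where $D'$ depends only on $D$.

The next lemma is a variant of results of \cite{Ras20,BHW22}. On the torus its proof is short.

\begin{lemma}\label{lem:hyp}
The graph $\CC$ is connected and hyperbolic. Every point of a geodesic from $a$ to $b$ is within distance $C$ of a bicorn of $(a,b)$.
\end{lemma}

\begin{proof}
Let $\mathcal L(a,b)$ be spanned by the vertices within distance $19$ of a bicorn of $(a,b)$.

We first show that it is connected. Let $z\ne b$ be a bicorn. Write $z=\alpha\cup\beta$ with $\alpha\subset a$ and $\beta\subset b$. If $z=a$, take instead for $\beta$ an arc of $a$ disjoint from $b$. If some period of $b$ meets at most three lines of $z$, then $d(z,b)\le19$. Otherwise Lemma \ref{lem:surgery}, with $c=b$, gives a bicorn $z'=\xi\cup\gamma$ with $\xi\subset\alpha$ and $d(z,z')\le19$.

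Here $\xi\ne\alpha$. This is clear if $\beta$ misses $b$. If $\beta\subset b$ and $\xi=\alpha$, then $\gamma$ and $\beta$ are different arcs of $b$ with the same endpoints. Then $b=\beta\cup\gamma$ has a period meeting at most three lines of $z$, a contradiction. Each endpoint of $\xi$ is an endpoint of $\alpha$ or of one of the finitely many components of $a\cap b$. So on repeating this step we reach $b$ after finitely many steps. Thus $\mathcal L(a,b)$, and hence $\CC$, is connected.

Now let $c$ be any curve. By Lemmas \ref{lem:dist}(i) and \ref{lem:surgery}, each bicorn of $(a,b)$ is within distance $19$ of a bicorn of $(a,c)$ or of $(c,b)$. Finally, if $d(a,b)\le1$, each bicorn other than $b$ has a period meeting at most three lines of $a$, so it is within distance $19$ of $a$. The criterion applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Recall a standard fact about an isometry $F$ of a $\Delta$--hyperbolic geodesic space, with stable translation length $\tau$. For every point $o$,
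\[
d(o,F^2o)\le d(o,Fo)+\tau+2\Delta;
\]
see \cite[Chapter 9]{CDP90}. So the Gromov product of $Fo$ and $F^{-1}o$ at $o$ is at least $(d(o,Fo)-\tau)/2-\Delta$. It follows that the midpoint $\mu$ of a geodesic from $o$ to $Fo$ satisfies $d(\mu,F\mu)\le\tau+C\Delta$.

Let $a'\neq a_0$ be a horizontal circle. Choose a PL element $g_0$ close to $g$, with $\|g_0\|\le\|g\|+1$ and with $b=g_0(a')$ disjoint from $g(a_0)$. Then $|b|\le\|g\|+2$. By Lemma \ref{lem:hyp}, some bicorn $z$ of $(a_0,b)$ is within distance $C$ of the midpoint of a geodesic from $a_0$ to $b$. Its size is at most $2(\|g\|+3)$.

Since $g$ is a pseudo-rotation, there is $n$ with $\|g^n\|+1\le n$. Let $g'$ be PL and so close to $g$ that $g'(a_0)$ misses $b$ and $\|g'^n\|\le n$. By Lemma \ref{lem:dist}(ii), we have $d(a_0,g'^{nr}a_0)\le4nr+7$ for all $r\ge1$. So $g'$ has stable translation length at most $4$.

Since $d(b,g'a_0)\le1$, the curve $z$ is within distance $C$ of the midpoint of a geodesic from $a_0$ to $g'a_0$. That midpoint is moved at most $C$ by $g'$, and therefore so is $z$.
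\end{proof}

\subsection{Short paths of small curves}

A geodesic of $\CC$ between small curves may pass through very large ones. We replace it by a chain in which consecutive curves are related as follows.

\begin{definition}
Curves $z$ and $z'$ are \emph{$R$--near} if there is a PL homeomorphism $\psi$ of $\T^2$ with $\size(\psi)\le R$ such that $\psi^{-1}(z)$ and $\psi^{-1}(z')$ have size at most $124$.
\end{definition}

If $z$ and $z'$ are $R$--near, then $|z|,|z'|\le CR$. Indeed, a period of either curve is covered by boundedly many translates of $\tilde\psi([0,1]^2)$.

\begin{lemma}\label{lem:near}
Suppose $z$ and $z'$ are $R$--near, with straighteners $h$ and $h'$ satisfying $\|h\|,\|h'\|\le R$. Then $h^{-1}h'$ is a $(C,CR)$--word.
\end{lemma}

\begin{proof}
Take $\psi$ as in the definition, and let $A$ be its action on homology. By Corollary \ref{cor:straight}, the curves $\psi^{-1}(z)$ and $\psi^{-1}(z')$ have straighteners $\omega$ and $\omega'$ with $\|\omega\|,\|\omega'\|\le C$. Then $k=\psi\omega A^{-1}$ and $k'=\psi\omega'A^{-1}$ are straighteners of $z$ and $z'$. By \eqref{eq:size}, we have $\|k\|,\|k'\|\le CR$. Write
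\[
h^{-1}h'=(h^{-1}k)\,(A\omega^{-1}\omega'A^{-1})\,(k'^{-1}h').
\]
Each outer factor carries a linear curve of length at most $CR$ to a linear curve. So it is a $(10,CR)$--word by Proposition \ref{prop:stab}.

By Theorem \ref{thm:militon}, $\omega^{-1}\omega'$ is a product of at most $C$ elements $v$ supported in standard squares. Each $v$ fixes some horizontal circle. So $AvA^{-1}$ fixes a linear curve of length at most $R$, and $\|AvA^{-1}\|\le CR$. Proposition \ref{prop:stab} applies to these factors as well.
\end{proof}

\begin{lemma}\label{lem:step}
Let $a_1,a_2$ be linear curves that meet exactly once, and let $c,c'$ be adjacent curves. Let $z\notin\{a_1,a_2\}$ be a bicorn of $(a_i,c)$ for some $i$. If $|a_1|,|a_2|,|z|\le R$, then $z$ is $8R$--near a bicorn of $(a_j,c')$ for some $j$.
\end{lemma}

\begin{proof}
Write $z=\alpha\cup\gamma$ with $\alpha\subset a_i$ and $\gamma\subset c$, where $\alpha$ is empty if $z=c$. One of $a_1,a_2$ is not parallel to $z$. Apply Lemma \ref{lem:frame} to $z$ and this curve, obtaining $\delta$ and $\psi$. Divide $\delta$ into two embedded arcs $\delta_1$ and $\delta_2$. Call $\alpha,\delta_1,\delta_2$ the \emph{base arcs}. Each lies in $a_1$ or $a_2$, and distinct lifts of any one of them are disjoint.

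Let $P$ be a period of $c'$. If $P$ meets at most one lift of each base arc, put $Q=P$. Otherwise let $Q$ be a minimal subarc of $P$ that meets two different lifts of a single base arc $\varepsilon$. In that case the endpoints of $Q$ lie on these two lifts, and its interior misses $p^{-1}(\varepsilon)$.

If $Q=P$, put $z'=c'$. If $Q\ne P$, let $z'$ be the union of the embedded arc $p(Q)$ and the arc of $\varepsilon$ joining its endpoints. This simple loop does not lift to a loop, so it is a curve. In both cases $z'$ is a bicorn of $(a_j,c')$ for some $j$. It has a period consisting of $Q$ and possibly part of one lift of a base arc.

By minimality, $Q$ meets at most two lifts of each base arc. Since $c$ and $c'$ share at most three points, $Q$ contains at most four points of $p^{-1}(\gamma)$.

Now apply $\tilde\psi^{-1}$. The graph $p^{-1}(z\cup\delta)$ becomes a tiling of the plane by parallelograms of diameter less than $2$. Each lift of a base arc also has diameter less than $2$. Thus $Q$ meets the graph in a subset of at most ten sets of diameter less than $2$. Either $Q$ lies in one tile, or it lies in the union of the $2$--neighborhoods of these ten sets. As $Q$ is connected, its diameter is at most $60$.

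So $\psi^{-1}(z')$ has a period of diameter at most $62$, and its size is at most $124$. Finally, $\psi^{-1}(z)=a_0$ and $\size(\psi)\le8R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Put $a_1=\ell$. Complete its primitive vector to a basis of $\Z^2$ by a vector that is no longer. This gives a linear curve $a_2$ meeting $a_1$ exactly once, with $|a_2|\le R$.

Let $b\ell=c_0,c_1,\dots,c_k=\ell$ be a geodesic, so $k\le K$. The curve $z_0=c_0$ is a bicorn of $(a_1,c_0)$ and has size at most $2R$. As long as $z_i\notin\{a_1,a_2\}$, use Lemma \ref{lem:step} to produce a bicorn $z_{i+1}$ of $(a_j,c_{i+1})$ for some $j$. The only bicorns of $(a_1,\ell)$ and $(a_2,\ell)$ are $a_1$ and $a_2$. So the process stops at a linear curve $z_m$ with $m\le K$.

Each step multiplies the bound on sizes by a universal constant. Hence all the $z_i$ have size at most $C_KR$, and consecutive ones are $C_KR$--near.

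If $m=0$, apply Proposition \ref{prop:stab} to $b$. Otherwise take the straighteners $h_0=b$ of $z_0$ and $h_m=\id$ of $z_m$. For $0<i<m$, take a straightener $h_i$ of $z_i$ from Corollary \ref{cor:straight}. Then
\[
b^{-1}=(h_0^{-1}h_1)(h_1^{-1}h_2)\cdots(h_{m-1}^{-1}h_m).
\]
After enlarging $C_K$, Lemma \ref{lem:near} applies to each of the $m\le K$ factors.
\end{proof}

\section{Distortion of pseudo-rotations}\label{sec:dist}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $f\in\langle S\rangle$, then $\|f^n\|\le|f^n|_S\max_{s\in S}\|s\|$. So every distorted element is a pseudo-rotation.

Conversely, take a countable set of pseudo-rotations. List it as $f_1,f_2,\dots$, with each element appearing infinitely often. For each $\nu$, choose $N_\nu$ so that
\[
\|f_\nu^{N_\nu}\|+1\le N_\nu/\nu^2.
\]
Powers of pseudo-rotations are pseudo-rotations. So Theorem \ref{thmB} gives $f_\nu^{N_\nu}=h_\nu w_\nu h_\nu^{-1}$, where $w_\nu$ is a $(C,CN_\nu/\nu^2)$--word.

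Form a sequence of letters as follows. In the odd positions, list the letters of $w_1$, then those of $w_2$, and so on. The letters of $w_\nu$ then occur among the first $C\nu$ terms. In the even positions, list enough letters to express every $f_\nu$ and every $h_\nu$, which is possible by Theorem \ref{thm:militon}.

Let $S$ be the finite set that Lemma \ref{lem:embed} provides for this sequence. Then $\langle S\rangle$ contains every $f_\nu$ and $h_\nu$, and $|w_\nu|_S\le CN_\nu/\nu$. For all $r\ge1$,
\[
|f_\nu^{rN_\nu}|_S\le2|h_\nu|_S+CrN_\nu/\nu.
\]
The limit $\lim_n|f_\nu^n|_S/n$ exists by subadditivity. Letting $r\to\infty$ shows that it is at most $C/\nu$. Each of our pseudo-rotations equals $f_\nu$ for arbitrarily large $\nu$, so its limit is zero.
\end{proof}

\section{Non-spreading but not distorted}\label{sec:three}

In dimension three, a homeomorphism can make steady progress along a knot whose lifts are compact. Displacement does not detect this, but linking does.

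\begin{proof}[Proof of Theorem \ref{thmC}]
Let $e=(0,0,1)$, and let $\theta\colon\T^3\to\R/\Z$ be the third coordinate. Let $J$ be a Whitehead double of a vertical circle in $\T^3=\R^3/\Z^3$. It lifts to a closed curve $\tilde J$, and the clasp gives $\lk(\tilde J,\tilde J+e)=\pm1$.

Identify a tubular neighborhood $N$ of $J$ with $(\R/\Z)\times D^2$. Define
\[
f(x,\zeta)=(x+1-|\zeta|,\,\zeta)
\]
on $N$, and extend by the identity. Scaling the term $1-|\zeta|$ gives an isotopy to the identity. The components of the preimage of $N$ in $\R^3$ are compact. One lift of $f$ preserves each of them and fixes all other points. So its iterates have uniformly bounded displacement.

Let $B=(\R/\Z)\times[0,1]\subset N$ be a radial annulus. Then $f$ acts on $B$ as a Dehn twist. A \emph{crossing arc} is a properly embedded arc joining the two boundary circles of $B$. Let $\tw(\gamma)\in\R$ be the total change of $x$ along a crossing arc $\gamma$, from the inner circle to the outer one. Disjoint crossing arcs have values of $\tw$ that differ by less than $1$. For $g\in\Homeo_0(\T^3)$, put $\theta_g=\theta\circ g|_B$.

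We claim that $\theta_g^{-1}(I)$ contains a crossing arc for every non-empty open interval $I\subset\R/\Z$. Fix $v\in I$. It suffices to show that some component of $\theta_g^{-1}(v)$ meets both boundary circles. If none does, there is an essential simple closed curve $c\subset B$ disjoint from $\theta_g^{-1}(v)$. Lift $B$ to a compact annulus containing $\tilde J$, and let $\tilde c$ be the lift of $c$ in it. Then $\tilde g(\tilde c)$ lies strictly between two horizontal planes at distance $1$. So a plane separates it from $\tilde g(\tilde c)+e$. On the other hand, $\tilde g$ preserves orientation and commutes with translation by $e$, so
\[
\lk(\tilde g(\tilde c),\tilde g(\tilde c)+e)=\lk(\tilde c,\tilde c+e)=\lk(\tilde J,\tilde J+e)\ne0.
\]
This contradiction proves the claim.

For each $g$, choose a crossing arc $\gamma_g\subset\theta_g^{-1}((0,\frac14))$, and put $\tau(g)=\tw(\gamma_g)$. Suppose $h$ moves every point by less than $1/8$. A crossing arc in $\theta_g^{-1}((\frac12,\frac58))$ is then disjoint from both $\gamma_g$ and $\gamma_{hg}$. Hence $|\tau(hg)-\tau(g)|\le2$.

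Such elements $h$ generate $\Homeo_0(\T^3)$. So for every finite set $S$ there is $C_S$ with
\[
|\tau(g)-\tau(\id)|\le C_S|g|_S\qquad\text{for all }g\in\langle S\rangle.
\]
The crossing arc $f^n(\gamma_{f^n})$ lies in $\theta_{\id}^{-1}((0,\frac14))$. By the same disjointness argument, its value of $\tw$ is within $2$ of $\tau(\id)$. But $f^n$ changes $\tw$ by exactly $n$ in absolute value. Therefore $|\tau(f^n)-\tau(\id)|\ge n-2$, and $|f^n|_S\ge(n-2)/C_S$ whenever $f\in\langle S\rangle$.
\end{proof}

\end{document}
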